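\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Self-maps of domains with quotients of finite volume]{On holomorphic self-maps of bounded domains with quotients of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded domains that have a quotient of finite volume and whose squeezing functions are bounded away from zero. We prove that if such a domain has discrete automorphism group, then the identity is isolated among all its holomorphic self-maps. It follows that no Teichm\"uller space of finite dimension at least two is holomorphically contractible. Such a space is not biholomorphic to any starlike domain, nor to any bounded domain with continuous boundary. Combined with a splitting theorem of Kuai, Liu and Wu, our result shows that each of these three properties characterizes the bounded symmetric domains in the class considered.
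\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The holomorphic self-maps of a bounded domain $D$ form a topological semigroup $\Hol(D,D)$, which is usually far larger than the automorphism group $\Aut(D)$. The domain is called \emph{holomorphically contractible} if the identity can be joined to a constant map by a path in $\Hol(D,D)$. Convex and starlike domains have this property, even when they have no automorphism but the identity. On the other hand, Zaidenberg and Lin \cite{ZL} found contractible bounded domains of holomorphy that do not have it. For Teichm\"uller spaces, the problem of holomorphic contractibility goes back to the 1970s, when it arose for punctured spheres (see \cite{Kr2}). We solve it here by means of the following notion of Deng, Guan and Zhang \cite{DGZ}, which grew out of the work of Liu, Sun and Yau \cite{LSY} and of Yeung \cite{Yeung}.

\begin{defn}
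Let $D\subset\C^n$ be a bounded domain and let $B^n$ be the unit ball. The \emph{squeezing function} $s_D(x)$ is the supremum of the numbers $r$ for which there is a holomorphic embedding $\psi:D\to B^n$ with $\psi(x)=0$ and $rB^n\subset\psi(D)$. The domain is \emph{holomorphic homogeneous regular} (HHR) if $\inf_D s_D>0$. A \emph{lattice} of an HHR domain $D$ is a discrete subgroup $\Gamma\subset\Aut(D)$, possibly with torsion, such that $\Gamma\backslash D$ has finite K\"ahler--Einstein volume.
\end{defn}

Domains with a quotient of finite volume are rigid in several ways. Frankel \cite{Fr1} proved that a bounded convex domain with a compact quotient is symmetric, and Kuai, Liu and Wu \cite{KLW} recently extended this to finite volume. They also showed that a contractible HHR domain with a lattice is the product of a symmetric domain and a manifold with discrete automorphism group; for compact quotients such a splitting is due to Nadel \cite{Nadel} and Frankel \cite{Fr2}. A bounded pseudoconvex domain covering a manifold of finite volume is a ball if its boundary is $C^2$, by Zimmer \cite{Z1}, and a product of balls if its boundary is piecewise $C^2$, by Pu and Wang \cite{PW}. For compact quotients Zimmer \cite{Z2} also treated $C^{1,1}$ boundaries.

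Our main result, Theorem \ref{thm:main}, makes no assumption on the boundary. It says that on an HHR domain with a lattice, the generator of any nontrivial one-parameter semigroup of holomorphic self-maps can be translated by the lattice and rescaled so as to converge to the generator of a nontrivial one-parameter group. Consequently, for every HHR domain $D$ with a lattice,
\begin{equation}\label{eq:intro}
\Aut(D)\text{ is discrete}\quad\Longleftrightarrow\quad \id\text{ is an isolated point of }\Hol(D,D).
\end{equation}

Teichm\"uller spaces of finite dimension at least two satisfy the left side of \eqref{eq:intro}, so none of them is holomorphically contractible. We also show that they have no starlike realization and no bounded realization with continuous boundary (Theorem \ref{thm:teich}). Bounded convex realizations were excluded by Markovic \cite{Mar} and Gekhtman and Markovic \cite{GM}, and realizations with $C^2$ or piecewise $C^2$ boundary in \cite{GS,Z1,PW}. For non-starlikeness of the Bers embedding, see \cite{Kr1}. The reader should know that holomorphic contractibility has been asserted for the Teichm\"uller spaces of punctured spheres by Krushkal \cite{Kr2}. Theorem \ref{thm:teich} contradicts that assertion. We have not examined the argument given there.

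With the splitting theorem of \cite{KLW}, we deduce that an HHR domain with a lattice is symmetric as soon as it is holomorphically contractible, or starlike, or has continuous boundary (Theorem \ref{thm:sym}). Bounded convex domains are HHR \cite{KZ}, so this extends the convex theorem of \cite{KLW}. The splitting theorem is not needed for \eqref{eq:intro} or for Teichm\"uller spaces. The results of \cite{Z1,PW} do not assume the HHR property, and we do not know whether it can be dropped from ours.

The proof rests on a maximum principle. The divergence of a holomorphic vector field is an eigenfunction of the K\"ahler--Einstein Laplacian, and for the generator of a semigroup its real part has a sign. Near a point where the argument of the divergence is almost extremal, the field is close to a multiple of a Killing field. The difficulty is that such points might escape to infinity in $\Gamma\backslash D$, whose ends have no known structure. If they escape, we use the embeddings that define $s_D$ to pass to a limit domain. The smallest elements of $\Gamma$ become commuting Killing fields there, and extremality bounds their growth. We prove that this bound is impossible. The use of small elements to force a return to the thick part is inspired by Kazhdan and Margulis \cite{KM} and by Eskin and Margulis \cite{EM}.

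The paper is arranged as follows. In \S\ref{sec:limits} we construct limit domains and limit vector fields. In \S\ref{sec:potentials} we prove the growth theorem for commuting Killing fields, and in \S\ref{sec:thin} we obtain such fields from the thin part of a quotient. The main theorem is proved in \S\ref{sec:main}. It is applied to symmetric domains in \S\ref{sec:sym} and to Teichm\"uller spaces in \S\ref{sec:teich}.

\section{Limits of domains and of maps close to the identity}\label{sec:limits}

This section contains the two compactness statements that we need. We first fix notation. A bounded pseudoconvex domain has a unique complete K\"ahler--Einstein metric $g$ \cite{CY,MY} normalized by
$$g_{j\bar k}=\partial_j\partial_{\bar k}\phi,\qquad \phi=\log\det(g_{j\bar k}).$$
We write $|\cdot|$, $d$, $B(x,R)$ and $dV$ for its norm, distance, balls and volume form, and put $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$. The Euclidean norm is $\|\cdot\|$. Convergence of holomorphic maps is always locally uniform.

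An HHR domain is Kobayashi complete and pseudoconvex \cite[\S4]{DGZ}. Its K\"ahler--Einstein metric has bounded curvature and is uniformly equivalent to its Kobayashi metric \cite[Theorem 2]{Yeung}.

\begin{thm}\label{thm:limit}
Let $D$ be an HHR domain, $0<a<\inf s_D$, and $x_j\in D$. Choose embeddings $\psi_j:D\to B^n$ with $\psi_j(x_j)=0$ and $aB^n\subset D_j:=\psi_j(D)$, and let $g_j$ be the K\"ahler--Einstein metric of $D_j$. After passing to a subsequence, there is a bounded domain $\Omega\ni0$, with a complete K\"ahler--Einstein metric $g$ of bounded curvature, such that:

(1) each compact subset of $\Omega$ lies in $D_j$ for large $j$, and $g_j\to g$ in $C^\infty_{loc}(\Omega)$;

(2) for each $R$, some compact subset of $\Omega$ contains the $g_j$-balls $B_j(0,R)$ for all large $j$.
\end{thm}

\begin{proof}
Let $g_0$ be the Euclidean metric. Comparison with the Kobayashi metric gives $g_j\geq cg_0$ on $D_j$ and $g_j\leq Cg_0$ on $\frac a2B^n$. Hence $\phi_j=\log\det g_j$ satisfies $\phi_j\geq-C$, $\phi_j(0)\leq C$ and $\Delta\phi_j=n$. Every point of $D$ is the center of a chart $\frac a2B^n$ with the same metric bounds. Harnack's inequality along a chain of such charts gives $\phi_j\leq C(R)$ on $B_j(0,R+1)$. Since $g_j\geq cg_0$, we get $g_j\leq C'(R)g_0$ on this ball. By completeness of $g_j$, the Euclidean distance $\delta_j$ to $\C^n\setminus D_j$ is at least some $r(R)>0$ on $B_j(0,R)$.

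Pass to a subsequence with $\delta_j\to\delta$ uniformly, and let $\Omega$ be the component of $\{\delta>0\}$ containing $0$. For large $j$ the connected set $B_j(0,R)$ lies in the compact set $\Omega\cap\{\delta\geq r(R)/2\}$. This proves (2).

On a compact subset of $\Omega$, the $g_j$ are defined for large $j$ and are uniformly equivalent to $g_0$, again by comparison with the Kobayashi metric. The interior estimates for the equation $\det(\partial\bar\partial\phi_j)=e^{\phi_j}$ give (1) along a subsequence. The limit is K\"ahler--Einstein and has bounded curvature. By (2) its balls are relatively compact, so it is complete.
\end{proof}

We identify a holomorphic vector field $X$ with the equation $\dot z=X(z)$. It is \emph{semicomplete} if its flow exists for all positive times, and \emph{complete} if its flow exists for all real times. The next lemma is a form of H.~Cartan's classical iteration argument \cite{Cartan}.

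\begin{lem}\label{lem:cartan}
Let $W\subset A$ be bounded domains in $\C^n$ and let $E\subset W$ be a closed Euclidean ball. Let $f_j$ be holomorphic maps from open sets containing $E$ to $\C^n$, with
$$0<\varepsilon_j:=\max_E\|f_j-\id\|\to0.$$
Assume that for each compact $K\subset W$ and all large $j$, the iterates $f_j^k$, $0\leq k\leq1/\varepsilon_j$, are defined on $K$ and map it into $A$. Then:

(1) a subsequence of $(f_j-\id)/\varepsilon_j$ converges on $W$ to a holomorphic vector field $Z\not\equiv0$;

(2) if $A$ is HHR, there are $t_1>0$ and holomorphic maps $\Psi_t:W\to A$, $0\leq t\leq t_1$, which agree with the flow of $Z$ near the center of $E$. If $\Psi_t(W)\subset W$ for all these $t$, then $Z$ is semicomplete on $W$.
\end{lem}

\begin{proof}
Let $r$ be the radius of $E$, let $E'$ be the concentric ball of radius $r/2$, and put $t_1=\min(1,r/2)$. For $0<\eta\leq t_1$ and $k\leq\eta/\varepsilon_j$, induction gives $\|f_j^k-\id\|\leq k\varepsilon_j\leq\eta$ on $E'$.

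Fix a compact set $K$ whose closed $2\delta$-neighborhood lies in $W$. The iterates are uniformly bounded. By the two-constants theorem, $\|f_j^k-\id\|\leq C\eta^\theta$ on that neighborhood for large $j$, with $C,\theta>0$ independent of $j,k,\eta$. So we can fix $\eta$ such that, on the $\delta$-neighborhood of $K$,
$$\|f_j^k-\id\|<\delta,\qquad\|df_j^k-I\|\leq\tfrac12\qquad(k\leq\eta/\varepsilon_j).$$
For $z\in K$, the vector $f_j^k(f_j(z))-f_j^k(z)$ then differs from $f_j(z)-z$ by at most $\frac12\|f_j(z)-z\|$. Summing over $k<m=\lfloor\eta/\varepsilon_j\rfloor$ gives
$$\tfrac m2\|f_j(z)-z\|\leq\|f_j^m(z)-z\|<\delta.$$
Thus $(f_j-\id)/\varepsilon_j$ is locally uniformly bounded. Montel's theorem gives (1), with $\max_E\|Z\|=1$.

By the convergence of Euler's method, $f_j^{\lfloor t/\varepsilon_j\rfloor}$ converges on $E'$ to the flow of $Z$ for $0\leq t\leq t_1$. By Vitali's theorem it converges on $W$ to a map $\Psi_t$, which depends continuously on $t$. If $A$ is HHR, its Kobayashi completeness gives $\Psi_t(W)\subset A$. If moreover $\Psi_t(W)\subset W$, the equation $\Psi_t(z)=z+\int_0^tZ(\Psi_s(z))\,ds$ extends from $E'$ to $W$ by the identity theorem. Every trajectory then exists for the time $t_1$, and hence for all positive times.
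\end{proof}

\begin{cor}\label{cor:fields}
Let $D_j$ be uniformly bounded domains such that each compact subset of the domain $W$ lies in $D_j$ for large $j$. Let $X_j\not\equiv0$ be semicomplete on $D_j$, and let $E\subset W$ be a closed ball. Then a subsequence of $X_j/\max_E\|X_j\|$ converges on $W$ to a nonzero holomorphic vector field.
\end{cor}

\begin{proof}
Take compact sets $K_j\subset D_j\cap W$ whose interiors exhaust $W$. Let $f_j$ be the flow of $X_j$ at a time $t_j>0$ so small that $\max_E\|f_j-\id\|\leq1/j$ and $\|(f_j-\id)/t_j-X_j\|\leq j^{-1}\max_E\|X_j\|$ on $K_j$. Now apply Lemma \ref{lem:cartan}(1).
\end{proof}

\section{Potentials and the growth of commuting vector fields}\label{sec:potentials}

In this section $\Omega$ is a bounded domain with a complete K\"ahler--Einstein metric of bounded curvature. Its complete holomorphic vector fields form a finite-dimensional real Lie algebra $\mathfrak g$. They are exactly the holomorphic Killing fields.

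The \emph{potential} of a holomorphic vector field $X$ is minus its divergence:
$$u_X=-\sum_j\bigl(\partial_jX^j+X^j\partial_j\phi\bigr).$$
It is complex linear in $X$ and independent of coordinates. As in Matsushima's work on the Fano case \cite{Mat}, the Einstein equation gives
\begin{equation}\label{eq:pot}
\partial_{\bar k}u_X=-g_{j\bar k}X^j,\qquad\Delta u_X=u_X.
\end{equation}
In particular $u_X$ determines $X$. The derivative of $dV$ along the flow of $X$ is $-2\re u_X\,dV$. Holomorphic self-maps do not increase $dV$, by the Schwarz lemma for volume forms \cite{Yau,MY}. A local holomorphic flow preserving $dV$ preserves the Ricci form, and hence $g$. Therefore
\begin{equation}\label{eq:sign}
X\text{ semicomplete}\ \Longrightarrow\ \re u_X\geq0,\qquad X\in\mathfrak g\ \Longleftrightarrow\ \re u_X\equiv0.
\end{equation}

For a nonzero subspace $\mathfrak a\subset\mathfrak g$ with a norm $\|\cdot\|_{\mathfrak a}$, put
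$$\sigma(y)=\log\min\{|Z(y)|:Z\in\mathfrak a,\ \|Z\|_{\mathfrak a}=1\}\in[-\infty,\infty).$$
The function $e^\sigma$ is continuous. The goal of this section is the following theorem, which is the heart of the paper.

\begin{thm}\label{thm:growth}
Let $\mathfrak a\subset\mathfrak g$ be a nonzero abelian subalgebra. Let $Y$ be a holomorphic vector field whose potential $v=u_Y$ is real and somewhere positive. Then there is no real solution of $\Delta Q=Q$ on $\Omega$ with
$$Q\geq v\sigma\quad\text{on }\{v>0\}.$$
\end{thm}

We prepare the proof with three lemmas. Arguments like the first one appear in work on the semisimplicity of automorphism groups; compare \cite{Fr1,Nadel}.

\begin{lem}\label{lem:abelian}
A basis $Z_1,\dots,Z_r$ of an abelian subalgebra $\mathfrak a\subset\mathfrak g$ is linearly independent over $\C$ at some point $y_0\in\Omega$.
\end{lem}

\begin{proof}
Choose $y_0$ where the real rank of the evaluation map $\mathfrak a\to T_{y_0}\Omega$ is maximal, and suppose that $Z\in\mathfrak a$ vanishes at $y_0$. Near $y_0$ there are smooth real functions $c_i$ with $\sum c_i(y)Z_i(y)=0$ and $Z=\sum c_i(y_0)Z_i$. Differentiation shows that the image of $L=\nabla Z(y_0)$ lies in the real span of the $Z_i(y_0)$. Also $L(Z_i(y_0))=\nabla_ZZ_i(y_0)=0$. So $L^2=0$, and $L=0$ because it is skew-symmetric. A Killing field with vanishing $1$-jet is zero. Thus the $Z_i(y_0)$ are independent over $\R$.

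Now suppose $Z(y_0)=iZ'(y_0)$ with $Z,Z'\in\mathfrak a$. The flows of $\mathfrak a$ preserve $Z-iZ'$, so this field vanishes along the orbit of $y_0$. Hence $s+it\mapsto\exp(sZ'+tZ)y_0$ is a holomorphic map $\C\to\Omega$. It is constant by Liouville's theorem, so $Z(y_0)=Z'(y_0)=0$ and $Z=Z'=0$.
\end{proof}

The second lemma uses the smoothing methods of G{\aa}rding and Nelson (see \cite{Nelson}). Let $\varphi_s$ be the flow of a field $T\in\mathfrak g$. Call a holomorphic function $f$ on $\Omega$ \emph{$T$-entire} if $(s,y)\mapsto f(\varphi_s(y))$ extends from $\R\times\Omega$ to a holomorphic function $\hat f$ on $\C\times\Omega$ that is bounded on $\{|\tau|\leq R\}\times\Omega$ for every $R$. These functions form an algebra of bounded functions.

\begin{lem}\label{lem:smooth}
Given $y_0\in\Omega$, there is a bounded holomorphic map $H:\Omega\to\C^n$ such that $dH(y_0)$ is invertible and the components of $ZH=dH(Z)$ are $T$-entire for all $Z\in\mathfrak g$.
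\end{lem}

\begin{proof}
Let $G$ be the identity component of $\Aut(\Omega)$ with a right Haar measure. Let $\chi\geq0$ be a smooth function on $G$ with compact support and integral $1$, and put $H_0(y)=\int_G\chi(\gamma)\gamma(y)\,d\gamma$. This map is bounded. Differentiation along $Z\in\mathfrak g$ can be transferred to $\chi$, so $ZH_0$ is bounded too. Extend $Z\mapsto ZH_0$ complex linearly to $\mathfrak g\otimes\C$.

Put $k(s)=\sqrt{\lambda/\pi}\,e^{-\lambda s^2}$ and $H=\int_\R k(s)\,H_0\circ\varphi_s\,ds$. Write $(\varphi_s)_*=e^{sL}$ on $\mathfrak g$. For real $\tau$,
$$(ZH)(\varphi_\tau(y))=\int_\R k(s-\tau)\,\bigl((e^{(s-\tau)L}Z)H_0\bigr)(\varphi_s(y))\,ds.$$
The Gaussian dominates the exponential growth of $e^{(s-\tau)L}$. So the right side is holomorphic for $(\tau,y)\in\C\times\Omega$ and is bounded when $\tau$ is bounded. Finally, $H\to\id$ as the support of $\chi$ shrinks to the identity and $\lambda\to\infty$. Hence $dH(y_0)$ can be made invertible.
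\end{proof}

The third lemma is a weighted maximum principle at infinity, proved by the integral method familiar from stochastic completeness.

\begin{lem}\label{lem:max}
Let $v$ be as in Theorem \ref{thm:growth}, let $N=\{v>0\}$, and let $c>0$. There is no $P\in L^1_{loc}(N)$ such that $P\geq1$ and
$$(1-\Delta)P\geq c\,v\,e^{-P/v}$$
on $N$ in the sense of distributions.
\end{lem}

\begin{proof}
Suppose there is. Choose $\lambda>0$ such that $q=\max(\lambda v-P,0)$ is positive on a set of positive measure. We have $q\leq\lambda v$, and $P/v<\lambda$ where $q>0$. Kato's inequality gives
$$\Delta q\geq(1+\delta)q,\qquad\delta=ce^{-\lambda}/\lambda.$$
In particular $q$ is a locally bounded subharmonic function, so it lies in $W^{1,2}_{loc}$. It vanishes where $v<1/\lambda$. Therefore $\rho=q/v$, extended by zero, lies in $W^{1,2}_{loc}(\Omega)$ and satisfies $0\leq\rho\leq\lambda$. Since $\Delta v=v$, the inequality for $q$ becomes
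$$\delta\int v^2\rho\,\xi\,dV\leq-\int v^2\re\langle\partial\rho,\partial\xi\rangle\,dV$$
for compactly supported $\xi\geq0$ in $W^{1,2}$. Take $\xi=\eta^2\rho^{k+1}$, where $k\geq1$ and $\eta$ is Lipschitz with compact support. Completing the square, we obtain
\begin{equation}\label{eq:cacc}
\delta\int v^2\rho^{k+2}\eta^2\,dV\leq\frac1{k+1}\int v^2\rho^{k+2}|\partial\eta|^2\,dV.
\end{equation}

The field $iY$ is Killing, so it is a Jacobi field along geodesics. As the curvature is bounded, $|\partial v|=|Y|$ grows at most exponentially. The same then holds for $|v|$, and it holds for the volume of balls by Bishop's theorem. Fix a point $o$ and $b>0$ so large that $\eta=e^{-b\,d(o,\cdot)}$ satisfies $\int v^2\eta^2\,dV<\infty$. By cutting off, \eqref{eq:cacc} holds for this $\eta$. Since $|\partial\eta|\leq b\eta$ and $\rho\not\equiv0$, we get $\delta(k+1)\leq b^2$ for all $k$, which is absurd.
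\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Suppose that $Q$ exists. We shall build a function $P$ of the kind excluded by Lemma \ref{lem:max}. By \eqref{eq:sign}, $T=iY$ is complete. Its flow $\varphi_s$ preserves $g$ and $Y$, and hence $v$ and $N=\{v>0\}$. Write $Y_\R=Y+\bar Y$ for the derivative along the flow of $Y$. By \eqref{eq:pot}, every real distribution $\xi$ satisfies
\begin{equation}\label{eq:product}
(\Delta-1)(v\xi)=v\Delta\xi-Y_\R\xi.
\end{equation}

\emph{Step 1: a bounded map with large energy.} Take $Z_1,\dots,Z_r$ and $y_0$ from Lemma \ref{lem:abelian}, and $H$ from Lemma \ref{lem:smooth}. We can select $r$ components $f=(f_1,\dots,f_r)$ of $H$ such that $J=\det(Z_if_k)$ does not vanish at $y_0$. The function $J$ is $T$-entire. After multiplying $f$ by a small constant, $|\hat J(\tau,y)|\leq1$ for $|\tau|\leq3$.

The matrix $(Z_if_k)$ is bounded, so its least singular value is at least a constant times $|J|$. Also $\|Zf\|^2\leq|Z|^2\sum_k|\partial f_k|^2=|Z|^2\Delta\|f\|^2$. Hence $e^{2\sigma}\Delta\|f\|^2\geq c|J|^2$ for some $c>0$. Since $f$ is bounded, so is $\Delta\|f\|^2$, by Yau's Schwarz lemma \cite{Yau}. The assumption on $Q$ now gives
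\begin{equation}\label{eq:energy}
c\,|J|^2e^{-2Q/v}\leq\Delta\|f\|^2\leq C\quad\text{on }N.
\end{equation}

\emph{Step 2: averaging $\log|J|^2$.} Put $p(\tau,y)=\log|\hat J(\tau,y)|^2$. Let $\chi\geq0$ be smooth with compact support in the unit disc and with integral $1$, and define
$$U(y)=\int_\C p(\tau,y)\chi(\tau)\,dA(\tau).$$
This is a nonpositive plurisubharmonic function. It is finite at $y_0$, and hence locally integrable.

For a nonpositive subharmonic function $p_0$ on $\{|\tau|<3\}$, the Riesz representation and Harnack's inequality give
$$\int_0^1|p_0(s)|\,ds+\int_{|\tau|\leq1}|p_0|\,dA\leq C_1\inf_{|\tau|\leq1}|p_0(\tau)|$$
with an absolute constant $C_1$. For $p_0=p(\cdot,y)$ the infimum is at most $|U(y)|$. In particular
\begin{equation}\label{eq:segment}
\int_0^1\log|J(\varphi_s(y))|^2\,ds\geq C_1U(y).
\end{equation}
Next, $\hat J(\tau,\varphi_s(y))=\hat J(\tau+s,y)$, so $Y\hat J=-i\partial_\tau\hat J$. Along the local flow of $Y$ we therefore have
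$$U(\exp(tY)y)=\int_\C p(\tau,y)\chi(\tau+it)\,dA(\tau).$$
Differentiating at $t=0$ and using the bound for the area integral of $|p_0|$, we find $|Y_\R U|\leq C_2|U|$. By \eqref{eq:product},
\begin{equation}\label{eq:U}
(\Delta-1)\bigl((v+C_2)U\bigr)=(v+C_2)\Delta U-Y_\R U-C_2U\geq0\quad\text{on }N.
\end{equation}

\emph{Step 3: the supersolution.} Both $f$ and $Yf=-iTf$ are bounded. Choose $C_3\geq1$ bounding $\|f\|^2$ and $\bigl|Y_\R\|f\|^2\bigr|$, and put $R=v(C_3-\|f\|^2)+C_3$. By \eqref{eq:product},
\begin{equation}\label{eq:R}
R\geq1,\qquad(1-\Delta)R\geq v\Delta\|f\|^2\quad\text{on }N.
\end{equation}
Let $\tilde Q=\int_0^1Q\circ\varphi_s\,ds$ and $\tilde R=\int_0^1R\circ\varphi_s\,ds$. Then $\Delta\tilde Q=\tilde Q$. From \eqref{eq:energy}, \eqref{eq:segment} and Jensen's inequality we get
\begin{equation}\label{eq:jensen}
c\exp\bigl(C_1U-2\tilde Q/v\bigr)\leq\int_0^1(\Delta\|f\|^2)\circ\varphi_s\,ds\leq C\quad\text{on }N.
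\end{equation}
In particular $2\tilde Q-C_1vU+C_4v\geq0$ on $N$ for some $C_4\geq0$. Define
$$P=2\tilde Q-C_1(v+C_2)U+C_4v+\tilde R.$$
On $N$ we have $P\geq\tilde R\geq1$ and $P/v\geq2\tilde Q/v-C_1U$. By \eqref{eq:U}, \eqref{eq:R} and \eqref{eq:jensen},
$$(1-\Delta)P\geq(1-\Delta)\tilde R\geq c\,v\exp\bigl(C_1U-2\tilde Q/v\bigr)\geq c\,v\,e^{-P/v}.$$
This contradicts Lemma \ref{lem:max}.
\end{proof}

\section{Thick and thin parts of the quotient}\label{sec:thin}

We now show that the abelian algebras of \S\ref{sec:potentials} appear whenever one goes to infinity in a quotient of finite volume. Let $D$ be an HHR domain with a lattice $\Gamma$. For $x\in D$ and $\gamma\in\Gamma$ put
$$|\gamma|_x=\sup_{y\in B(x,1)}d(y,\gamma y),\qquad\ell(x)=\min\Bigl(1,\min_{\gamma\neq\id}|\gamma|_x\Bigr).$$
The minimum exists and is positive, since $\Gamma$ acts properly discontinuously.

\begin{lem}\label{lem:thick}
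For every $\varepsilon>0$ there is a compact set $K\subset D$ with $\{\ell\geq\varepsilon\}\subset\Gamma K$.
\end{lem}

\begin{proof}
Let $\ell(x)\geq\varepsilon$. The elements $\gamma$ with $d(x,\gamma x)\leq2$ restrict to isometric embeddings $B(x,1)\to B(x,3)$, and these are $\varepsilon$-separated in the uniform distance. By the Bishop--Gromov theorem, both balls have $\varepsilon/10$-nets of cardinality bounded independently of $x$. So the number of such $\gamma$ is bounded independently of $x$. The charts in the proof of Theorem \ref{thm:limit} give a uniform lower bound for the volume of $B(x,1)$. Hence the image of $B(x,1)$ in $\Gamma\backslash D$ has volume at least $c(\varepsilon)>0$.

Since the total volume is finite, the image of $\{\ell\geq\varepsilon\}$ has no infinite $2$-separated subset. It is therefore bounded, and the lemma follows from completeness.
\end{proof}

\begin{prop}\label{prop:thin}
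In the situation of Theorem \ref{thm:limit}, suppose $\ell(x_j)\to0$, and put
$$V_j=\log\frac{\ell\circ\psi_j^{-1}}{\ell(x_j)}.$$
Then the $V_j$ are locally uniformly bounded on $\Omega$. After passing to a subsequence, there are a nonzero abelian subalgebra $\mathfrak a\subset\mathfrak g$, a norm on $\mathfrak a$, and a dense sequence $y_k$ in $\Omega$ such that
\begin{equation}\label{eq:thin}
\liminf_{j\to\infty}V_j(y_k)\geq\sigma(y_k)\quad\text{for all }k.
\end{equation}
\end{prop}

\begin{proof}
Let $\Gamma$ act on $D_j$ through $\psi_j$, put $\ell_j=\ell(x_j)$, and fix a closed ball $E\subset\Omega$. Let $z_j,z_j'$ stay in a compact subset of $\Omega$, and let $\gamma_j\neq\id$ satisfy $|\gamma_j|_{z_j}\to0$. We claim that the ratios of the three numbers
\begin{equation}\label{eq:three}
|\gamma_j|_{z_j},\qquad|\gamma_j|_{z_j'},\qquad\varepsilon_j=\max_E\|\gamma_j-\id\|
\end{equation}
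are bounded above and below.

It suffices to prove this along a subsequence of any given subsequence, so we may assume that $z_j$ and $z_j'$ converge. By Theorem \ref{thm:limit}, each of the sequences of balls $B_j(z_j,1)$ and $B_j(z_j',1)$ eventually contains a fixed open set and lies in a fixed compact subset of $\Omega$. Thus $\gamma_j\to\id$ on an open set, and on $\Omega$ by Vitali's theorem. By Lemma \ref{lem:cartan} we may assume $(\gamma_j-\id)/\varepsilon_j\to Z\not\equiv0$. Then $d_j(y,\gamma_jy)/\varepsilon_j\to|Z(y)|$ locally uniformly. As $Z$ vanishes on no open set, the claim follows.

Apply the claim to elements realizing $\ell$ at $0$, and then to elements realizing $\ell$ at points $z_j$ of a compact set. This bounds $V_j(z_j)$ first from above and then from below.

Let $y_k$ be dense in $\Omega$. For large $j$ choose $\gamma_{j,k}\neq\id$ with $|\gamma_{j,k}|_{y_k}=\ell_je^{V_j(y_k)}$. By the claim about \eqref{eq:three}, Lemma \ref{lem:cartan} and a diagonal argument, we may assume
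$$(\gamma_{j,k}-\id)/\ell_j\to Z_k\not\equiv0\quad\text{for every }k.$$
Divide the equation $\gamma_{j,k}^*g_j-g_j=0$ by $\ell_j$ and pass to the limit. We see that $Z_k$ is Killing, so $Z_k\in\mathfrak g$.

The $Z_k$ commute by the classical commutator argument of Zassenhaus. Indeed, locally uniformly,
$$\gamma_{j,k}\circ\gamma_{j,m}-\gamma_{j,m}\circ\gamma_{j,k}=\ell_j^2\bigl(dZ_k(Z_m)-dZ_m(Z_k)+o(1)\bigr).$$
So $\gamma=(\gamma_{j,k}\gamma_{j,m})^{-1}\gamma_{j,m}\gamma_{j,k}$ satisfies $|\gamma|_0=O(\ell_j^2)<\ell_j$ for large $j$, which forces $\gamma=\id$. The displayed formula then gives $[Z_k,Z_m]=0$.

Let $\mathfrak a$ be the real span of the $Z_k$. Put $\|Z\|_{\mathfrak a}=\max_K|Z|$, where $K\subset\Omega$ is a compact set containing $B_j(0,1)$ for large $j$. From $|\gamma_{j,k}|_0\geq\ell_j$ we get $\|Z_k\|_{\mathfrak a}\geq1$. Therefore
$$\liminf_je^{V_j(y_k)}\geq\lim_j\frac{d_j(y_k,\gamma_{j,k}y_k)}{\ell_j}=|Z_k(y_k)|\geq e^{\sigma(y_k)}.\qedhere$$
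\end{proof}

\section{From semigroups to groups}\label{sec:main}

In this section we prove the main result.

\begin{thm}\label{thm:main}
Let $D$ be an HHR domain with a lattice $\Gamma$, and let $X\not\equiv0$ be a semicomplete holomorphic vector field on $D$. Then there are $\gamma_j\in\Gamma$ and $c_j\in\C$ such that $c_j(\gamma_j)_*X$ converges to a nonzero complete holomorphic vector field on $D$.
\end{thm}

Write $u=u_X=h+iv$. If $h\equiv0$, then $X$ is complete and there is nothing to prove. Otherwise $h>0$, by \eqref{eq:sign} and the strong maximum principle. Put
$$w=v/h,\qquad M=\sup_D|w|\in[0,\infty].$$
We first show that this supremum is already reached on a thick part.

\begin{prop}\label{prop:sup}
There is $\varepsilon>0$ such that $\sup_{\{\ell\geq\varepsilon\}}|w|=M$.
\end{prop}

\begin{proof}
Suppose not. Then $M>0$, $|w|$ is bounded on every set $\{\ell\geq\varepsilon\}$, and
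\begin{equation}\label{eq:escape}
|w(x_j)|\to M\quad\Longrightarrow\quad\ell(x_j)\to0.
\end{equation}
In each of the two cases below we choose points with $|w(x_j)|\to M$. We then apply Theorem \ref{thm:limit} and Proposition \ref{prop:thin}, and transfer $X,u,h,v,w$ to $D_j$, where we denote them by $X_j,u_j,h_j,v_j,w_j$. By Harnack's inequality and elliptic estimates, we may assume that $h_j/h_j(0)$ converges smoothly to a positive solution $h_\infty$ of $\Delta h_\infty=h_\infty$ on $\Omega$.

\emph{Case 1: $|w|\ell^\beta$ is bounded for every $\beta>0$.} Put $\beta_j=1/j$ and choose $x_j$ with
$$(1+\beta_j^2)\,|w(x_j)|\,\ell(x_j)^{\beta_j}\geq\sup_D|w|\ell^{\beta_j}.$$
Since $\ell\leq1$ and $\ell^{\beta_j}\to1$ pointwise, $|w(x_j)|\to M$. Define
$$\kappa_j=\frac1{\beta_j}\Bigl(1-\frac{w_j}{w_j(0)}\Bigr).$$
Then $\kappa_j(0)=0$. By the choice of $x_j$, locally uniformly on $\Omega$,
\begin{equation}\label{eq:kappa}
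\kappa_j\geq\frac{1-(1+\beta_j^2)e^{-\beta_jV_j}}{\beta_j}=V_j+O(\beta_j).
\end{equation}
In particular $\kappa_j\geq-C$ on any given relatively compact subdomain of $\Omega$. The function $h_j\kappa_j$ is a linear combination of $h_j$ and $v_j$, so it solves the same equation as they do. Harnack's inequality, applied to $(\kappa_j+C)h_j/h_j(0)$, shows that a subsequence of $\kappa_j$ converges smoothly on $\Omega$ to a function $\kappa$. The function $Q=h_\infty\kappa$ solves $\Delta Q=Q$. By \eqref{eq:kappa}, \eqref{eq:thin} and continuity, $\kappa\geq\sigma$. Thus $Q\geq h_\infty\sigma$.

Moreover,
$$\frac{u_j}{u_j(0)}=\frac{h_j}{h_j(0)}\Bigl(1-\beta_j\kappa_j\frac{iw_j(0)}{1+iw_j(0)}\Bigr)\to h_\infty$$
smoothly. By \eqref{eq:pot}, $X_j/u_j(0)$ converges to a holomorphic vector field on $\Omega$ with the real, positive potential $h_\infty$. This contradicts Theorem \ref{thm:growth}.

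\emph{Case 2: $|w|\ell^\beta$ is unbounded for some $\beta>0$.} Choose $x_j\in\{\ell\geq1/j\}$ at which $|w|\ell^\beta$ is at least half of its supremum over that set. Then $|w(x_j)|\to\infty=M$, and
\begin{equation}\label{eq:decay}
|w_j|\leq2|w_j(0)|e^{-\beta V_j}\quad\text{wherever }V_j\geq0.
\end{equation}
By Corollary \ref{cor:fields} we may assume $X_j/a_j\to X_\infty\not\equiv0$ on $\Omega$ for some $a_j>0$. The potentials converge too, so $|v_j(0)|/a_j\leq C$. Hence $h_j(0)/a_j\leq C/|w_j(0)|\to0$, and so $h_j/a_j\to0$. The potential of $X_\infty$ is therefore $iv_\infty$, where $v_\infty=\lim v_j/a_j$ is real and not identically zero.

By \eqref{eq:decay}, wherever $V_j\geq0$ we have
$$\frac{|v_j|}{a_j}\leq2C\,\frac{h_j}{h_j(0)}\,e^{-\beta V_j}.$$
At the points $y_k$ with $\sigma(y_k)>0$, \eqref{eq:thin} now gives $|v_\infty|\leq2Ch_\infty e^{-\beta\sigma}$. By continuity,
$$|v_\infty|\max(\sigma,0)\leq Q:=\frac{2C}{\beta}h_\infty\quad\text{on }\Omega.$$
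The fields $\mp iX_\infty$ have the real potentials $\pm v_\infty$, and one of these is somewhere positive. This again contradicts Theorem \ref{thm:growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:sup} and Lemma \ref{lem:thick}, there are $x_j\in D$ and $\gamma_j\in\Gamma$ with $|w(x_j)|\to M$ and $\gamma_jx_j\to x\in D$. By Corollary \ref{cor:fields} we may assume $(\gamma_j)_*X/a_j\to X_\infty\not\equiv0$ on $D$ for some $a_j>0$. The potential of $X_\infty$ is
$$h_\infty+iv_\infty=\lim\,(u\circ\gamma_j^{-1})/a_j,\qquad h_\infty\geq0.$$

If $M=\infty$, then $h_\infty(x)=0$. The strong maximum principle gives $h_\infty\equiv0$, so $X_\infty$ is complete.

If $M<\infty$, we may assume $\pm w(x_j)\to M$ for a fixed choice of sign. Then $Mh_\infty\mp v_\infty$ is a nonnegative eigenfunction that vanishes at $x$, and hence everywhere. The potential of $X_\infty$ is thus $(1\pm iM)h_\infty$. By \eqref{eq:sign}, $iX_\infty/(1\pm iM)$ is complete.
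\end{proof}

\begin{cor}\label{cor:isolated}
Let $D$ be an HHR domain with a lattice. Then $\Aut(D)$ is discrete if and only if the identity is isolated in $\Hol(D,D)$.
\end{cor}

\begin{proof}
If self-maps $f_j\neq\id$ converge to $\id$, Lemma \ref{lem:cartan} with $W=A=D$ gives a nonzero semicomplete field. Theorem \ref{thm:main} then gives a nonzero complete one, so $\Aut(D)$ is not discrete. The other implication is obvious.
\end{proof}

\section{Characterizations of bounded symmetric domains}\label{sec:sym}

We say that a domain has \emph{continuous boundary} if, near each boundary point and in suitable real affine coordinates, it is the region above the graph of a continuous function. This section is devoted to the following theorem.

\begin{thm}\label{thm:sym}
For an HHR domain $D\subset\C^n$ with a lattice, the following are equivalent:

(1) $D$ is biholomorphic to a bounded symmetric domain;

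(2) $D$ is biholomorphic to a starlike domain in $\C^n$;

(3) $D$ is holomorphically contractible;

(4) $D$ is biholomorphic to a bounded domain with continuous boundary.
\end{thm}

We use the following result of Kuai, Liu and Wu.

\begin{thm}[{\cite[Theorem 2]{KLW}}]\label{thm:KLW}
A contractible HHR domain with a lattice is biholomorphic to $S\times F$, where $S$ is a bounded symmetric domain, possibly a point, and $F$ is a contractible complex manifold with discrete automorphism group.
\end{thm}

We also need a known consequence of finite volume; see \cite[\S2]{KLW}.

\begin{lem}\label{lem:liouville}
Let $D$ be an HHR domain with a lattice $\Gamma$, and let $f:D\to\C^m$ be bounded and holomorphic. There are $\gamma_j\in\Gamma$ such that $f\circ\gamma_j$ converges to a constant of norm $\sup_D\|f\|$.
\end{lem}

\begin{proof}
The function $q=\sup_{\gamma}\|f\circ\gamma\|^2$ is bounded, locally Lipschitz, plurisubharmonic and $\Gamma$-invariant. On $\Gamma\backslash D$ it satisfies $\int\eta^2|\partial q|^2\leq4\int q^2|\partial\eta|^2$ for all Lipschitz cutoffs $\eta$. By completeness and finite volume, $q$ is constant, so $q=\sup_D\|f\|^2$. Fix $x$ and choose $\gamma_j$ with $\|f(\gamma_jx)\|\to\sup_D\|f\|$. Any limit of $f\circ\gamma_j$ attains its maximal norm at $x$, and so is constant.
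\end{proof}

\begin{prop}\label{prop:factor}
Let $D$ be an HHR domain with a lattice. Suppose there is a biholomorphism $\iota:S\times F\to D$, where $S$ is a bounded symmetric domain or a point, $\dim F>0$, and $\Aut(F)$ is discrete. Then:

(1) every semicomplete field on $S\times F$ that is tangent to $F$ is zero;

(2) the identity is isolated in $\Hol(F,F)$;

(3) $D$ does not have continuous boundary.
\end{prop}

\begin{proof}
(1) The symmetry of $S$ at $\zeta$ gives an isometry of $S\times F$ with fixed set $\{\zeta\}\times F$. Along that set its differential is $-1$ on $TS$ and $+1$ on $TF$. Hence $TS\perp TF$, and $\{\zeta\}\times F$ is complete and totally geodesic. The $F$-component of a complete field therefore restricts to a holomorphic Killing field on each $\{\zeta\}\times F$. It vanishes, since $\Aut(F)$ is discrete.

So the complete fields are tangent to $S$, and they span $TS$. It follows that every automorphism preserves $TS$ and its orthogonal complement $TF$, and is thus a product of automorphisms of the factors. If a nonzero semicomplete field were tangent to $F$, Theorem \ref{thm:main} would give a nonzero complete field tangent to $F$, which is impossible.

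(2) Let $\pi:D\to S$ be the projection. If the identity of $F$ is not isolated, there are self-maps $f_j\neq\id$ of $D$ with $f_j\to\id$ and $\pi\circ f_j=\pi$. Lemma \ref{lem:cartan} gives a nonzero semicomplete field $Z$ with $d\pi(Z)=0$, contrary to (1).

(3) We may assume $0\in S\subset\C^m$. Let $\mathcal E$ be the closure of $\{\iota\circ(\id\times\gamma):\gamma\in\Aut(F)\}$ in $\Hol(S\times F,\C^n)$. It is compact and invariant under composition with the maps $\id\times\gamma$. Since automorphisms of $S\times F$ are products, Lemma \ref{lem:liouville} applies to bounded holomorphic maps on $F$, with $\gamma_j\in\Aut(F)$.

Apply it first to the vector of all $m\times m$ minors of $\partial_\zeta\iota(0,y)$, which is bounded and nonzero. We obtain $\Phi_0\in\mathcal E$ for which this vector is a nonzero constant. (If $m=0$, take $\Phi_0=\iota$.) Let $\zeta_k$ be dense in $S$. Applying the lemma to $\Phi_{k-1}(\zeta_k,\cdot)$, we obtain inductively $\Phi_k\in\mathcal E$ such that $\Phi_k(\zeta_k,\cdot)$ is constant. A function of $y$ that has been made constant keeps its value at all later steps. A limit $\Phi$ of the $\Phi_k$ therefore depends only on $\zeta$ and is an immersion at $\zeta=0$.

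Thus there are $\alpha_j\in\Aut(D)$ converging to $\alpha=\Phi\circ\pi$. Since $\dim F>0$, $\alpha$ is not an automorphism. By Cartan's theorem on limits of automorphisms, $\alpha(D)\subset\partial D$.

Suppose that $D$ has continuous boundary. There are a neighborhood $O$ of $\Phi(0)$ and a vector $e$ such that $z+te\in D$ for $z\in\overline D\cap O$ and $0<t\leq1$. Choose a ball $S_0\subset S$ about $0$ on which $\Phi$ is an immersion with values in $O$. Put $W=\pi^{-1}(S_0)$, and fix a closed ball $E\subset W$. On each compact subset of $W$, the maps
$$f_{j,t}=\alpha_j^{-1}\circ(\alpha_j+te),\qquad0\leq t\leq1,$$
are defined for large $j$ and take values in $D$.

For fixed $t>0$ and $z\in W$, the points $\alpha_j(z)+te$ converge in $D$. Since $\alpha(D)\subset\partial D$, the points $f_{j,t}(z)$ leave every compact subset of $D$. By passing to a subsequence and using continuity in $t$, we find $0<t_j\leq j^{-2}$ such that $f_j=f_{j,t_j}$ satisfies $\max_E\|f_j-\id\|=1/j$ for large $j$. For $k\leq j$ we have $f_j^k=f_{j,kt_j}$. So Lemma \ref{lem:cartan} applies with $A=D$, and gives a nonzero field $Z$ on $W$ and maps $\Psi_t:W\to D$. Moreover,
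$$d\alpha(Z)=\lim j(\alpha_j\circ f_j-\alpha_j)=\lim jt_je=0,$$
and hence $d\pi(Z)=0$. Thus $\pi\circ\Psi_t=\pi$ near the center of $E$, and so on $W$. It follows that $\Psi_t(W)\subset W$, and $Z$ is semicomplete. Restrict $Z$ to a fiber of $\pi$ on which it is not zero, and extend it to $S\times F$ independently of $\zeta$. This contradicts (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The Harish-Chandra realization of a symmetric domain is bounded and convex, so (1) implies (2) and (4). Clearly (2) implies (3).

Assume (3). Then $D$ is contractible, so $D\cong S\times F$ as in Theorem \ref{thm:KLW}. Being a holomorphic retract of $D$, the factor $F$ is holomorphically contractible. By Proposition \ref{prop:factor}(2) it is a point.

Assume (4); we may suppose that $D$ itself has continuous boundary. We show that $D$ is contractible by a known argument (see \cite[\S3]{Z2}). By Lemma \ref{lem:liouville}, a sequence in $\Gamma$ converges to a constant $p\in\partial D$. The point $p$ has a neighborhood $O$ such that $D\cap O$ is contractible, and every compact subset of $D$ is moved into $D\cap O$ by some automorphism. So all homotopy groups of $D$ vanish, and $D$ is contractible. Again $D\cong S\times F$, and $F$ is a point by Proposition \ref{prop:factor}(3).
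\end{proof}

\section{Self-maps of Teichm\"uller spaces}\label{sec:teich}

We end with the application that motivated this work. Let $\mathcal T_{g,k}$ be the Teichm\"uller space of Riemann surfaces of genus $g$ with $k$ punctures.

\begin{thm}\label{thm:teich}
Suppose $3g-3+k\geq2$. Then:

(1) the identity is isolated in $\Hol(\mathcal T_{g,k},\mathcal T_{g,k})$;

(2) $\mathcal T_{g,k}$ is not holomorphically contractible, and it has no nontrivial continuous one-parameter semigroup of holomorphic self-maps;

(3) $\mathcal T_{g,k}$ is not biholomorphic to a starlike domain, bounded or not;

(4) $\mathcal T_{g,k}$ is not biholomorphic to a bounded domain with continuous boundary.
\end{thm}

\begin{proof}
The Bers embeddings show that $\mathcal T_{g,k}$ is an HHR domain \cite{LSY,Yeung}. Its quotient by the mapping class group has finite K\"ahler--Einstein volume \cite{McM,LSY}. Its automorphism group is discrete by the theorems of Royden \cite{Roy} and Earle and Kra \cite{EK}. So (1) follows from Corollary \ref{cor:isolated}, and (2) and (3) follow from (1). Assertion (4) is Proposition \ref{prop:factor}(3) with $S$ a point.
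\end{proof}

\begin{rem}
The bound on the dimension is sharp, since a one-dimensional Teichm\"uller space is a disc.
\end{rem}

\begin{rem}
The same proof applies to every HHR domain with a lattice and with discrete automorphism group. By \cite{KLW}, these include all two-dimensional Bers--Griffiths domains other than the bidisc.
\end{rem}

\end{document}
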